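\documentclass[oneside,a4paper,11pt,reqno]{amsart}

\usepackage[margin=30mm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{mathrsfs,dsfont,amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\1}{\mathds{1}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\tr}{\operatorname{Tr}}
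\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\nn}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[Superfluidity of the low density Bose gas]{Superfluidity of the low density Bose gas in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a three-dimensional Bose gas with a repulsive two-body or three-body interaction, at a small but fixed density. We show that its superfluid fraction, defined by the response of the free energy to a twisted boundary condition, stays close to one in the thermodynamic limit. This holds at zero and at low positive temperature, and in an arbitrary weak external potential. The Hess--Fairbank effect and the quantization of circulation follow, up to errors that are small uniformly in the volume. Superfluidity in the Gross--Pitaevskii limit was established by Lieb--Seiringer--Yngvason (2002).
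\end{abstract}

\maketitle

\section{Introduction}

Superfluidity was discovered in liquid helium in 1938~\cite{Kapitza,AllMis}. Its signature in equilibrium is that the fluid does not follow a slowly moving container~\cite{HesFai}, and that at higher velocities its circulation takes only quantized values~\cite{Onsager}. Landau~\cite{Landau} and Bogoliubov~\cite{Bogoliubov} explained why a repulsive Bose gas should be superfluid. A derivation from the many-body Schr\"odinger operator, for a fixed interaction, a fixed density and an arbitrarily large volume, has to our knowledge been missing.

The standard definition~\cite{Leggett,FBJ} is the following. Put $N=\rho L^3$ particles in a periodic box of side $L$, and require the wave function to acquire a phase $e^{\ii\varphi}$ when a particle goes once around the box in a given direction. If $F_N(\varphi)$ is the resulting free energy, the superfluid density $\rho_s$ is the coefficient in
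\begin{equation}\label{eq:intro}
F_N(\varphi)-F_N(0)\simeq \rho_s L\varphi^2 .
\end{equation}
Lieb, Seiringer and Yngvason~\cite{LSY} proved~\eqref{eq:intro} with $\rho_s=\rho$ for the ground state in the Gross--Pitaevskii limit, where $L$ is comparable to the healing length. The thermodynamic limit is of a different nature, because the right side of~\eqref{eq:intro} is of order $L$ while $F_N$ is of order $L^3$. The energy per volume has been computed with great precision, starting with Dyson~\cite{Dyson} and Lieb--Yngvason~\cite{LY} and continuing with~\cite{YauYin,FouSol,BBCOS}. The errors in such expansions are proportional to the volume, so they cannot detect $\rho_s$.

Bose--Einstein condensation in the thermodynamic limit was obtained very recently in the preprints~\cite{OAI1,OAI2,OAI3}. Condensation does not imply superfluidity, however. An ideal gas in a potential with a bound state is fully condensed and has $\rho_s=0$, and an interacting example with complete condensation and arbitrarily small $\rho_s$ is given in~\cite{KMSY}. The example of the ideal gas also shows where the interaction matters: it should make~\eqref{eq:intro} stable under impurities.

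For three-body interactions, the leading order of the ground state energy was found by Nam, Ricaud and Triay~\cite{NRT}, who also proved condensation in the Gross--Pitaevskii limit~\cite{NRT-GP}. See~\cite{JunVis} for hard cores and~\cite{TriVis} for the dynamics. Our purpose is to prove~\eqref{eq:intro} in the thermodynamic limit, with $\rho_s/\rho$ arbitrarily close to one, for both two-body and three-body interactions and in the presence of impurities. The only input specific to the interaction is the leading order of the energy from~\cite{Dyson,LY,NRT}. No result on condensation is used.

\section{Main result}

\subsection{Model}
Let $k\in\{2,3\}$. Let $V:(\R^3)^{k-1}\to[0,\infty)$ be bounded, supported in the ball of radius $R_0$, and not zero almost everywhere. We assume that $V(x_1-x_2,\dots,x_1-x_k)$ is symmetric in $x_1,\dots,x_k$, and that $V$ is radial if $k=2$. On the torus $\Omega=(\R/L\Z)^3$ we consider
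\begin{equation}\label{eq:H}
H_N(\varphi)=\sum_{j=1}^N\Big[\Big(-\ii\nabla_{x_j}+\frac{\varphi}{L}e_1\Big)^2+U(x_j)\Big]+W
\end{equation}
on $L^2_s(\Omega^N)$, where $U\in L^\infty(\Omega,\R)$ is an external potential and
\[
W=\sum_{i_1<\dots<i_k}V(x_{i_1}-x_{i_2},\dots,x_{i_1}-x_{i_k}).
\]
A gauge transformation turns $\varphi$ into a twist of the boundary condition. The free energy at temperature $T=1/\beta$,
\[
F_N(\varphi)=-T\log\tr e^{-\beta H_N(\varphi)},
\]
is therefore $2\pi$-periodic in $\varphi$. At $T=0$ we set $F_N(\varphi)=\inf\operatorname{spec}H_N(\varphi)$. We write $\rho=N/L^3$ and
\[
\mu=\rho^{k-1},
\]
which is the order of magnitude of the chemical potential.

\subsection{Scattering energy}
The scattering energy of $V$ is
\[
b=\inf_{f\in\dot H^1(\R^{3(k-1)})}\int\Big(\Big|\sum_{i=1}^{k-1}\nabla_if\Big|^2+\sum_{i=1}^{k-1}|\nabla_if|^2+V|1-f|^2\Big)>0 .
\]
It is $8\pi$ times the scattering length if $k=2$, and it is the quantity $b_{\mathcal M}(V)$ of~\cite{NRT} if $k=3$. We will use two known facts, in which $o(1)$ refers to $\rho\to0$. First, for $U=0$,
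\begin{equation}\label{eq:input1}
\limsup_{N\to\infty,\ N/L^3=\rho}\frac{\inf\operatorname{spec}H_N(0)}{N}\le\frac{b\mu}{k!}(1+o(1)).
\end{equation}
Second, let $E(j,d_1)$ be the ground state energy of $j$ particles in a Neumann box of side $d_1\in[\rho^{-3/8},2\rho^{-3/8}]$, again with $U=0$. Then, uniformly for $x=j/(\rho d_1^3)\le10$,
\begin{equation}\label{eq:input2}
E(j,d_1)\ge\frac{b\mu}{k!}\rho d_1^3\,\big(x^k-o(1)\big).
\end{equation}
See~\cite[Theorems 2.2 and 2.4]{LSSY} for $k=2$, and~\cite[Theorem 1 and Proposition 4]{NRT} for $k=3$.

\subsection{Main result}

\begin{theorem}[Superfluidity]\label{thm}
Let $V$ be as above and let $\eps>0$. There exist $\kappa,\rho_0>0$ such that for every $0<\rho\le\rho_0$ there is an $N_0$ with the following property. If $N\ge N_0$, $L^3=N/\rho$ and
\[
0\le T\le\kappa\mu,\qquad \|U\|_{L^\infty}\le\kappa\mu,
\]
then for all $|\varphi|\le\pi$,
\begin{equation}\label{eq:main}
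(1-\eps)\rho L\varphi^2\le F_N(\varphi)-F_N(0)\le\rho L\varphi^2 .
\end{equation}
\end{theorem}

Since $N_0$ does not depend on $\varphi$, $T$ or $U$, we get $\rho_s\ge(1-\eps)\rho$ in whichever order the limits $L\to\infty$, $\varphi\to0$ and $T\to0$ are taken.

Suppose now that the container, represented by $U$, moves with velocity $2\theta e_1/L$. In the moving frame the Hamiltonian is $H_N(0)-2\theta\mathcal P/L$, where $\mathcal P=-\ii\sum_je_1\cdot\nabla_{x_j}$.

\begin{corollary}[Quantization of circulation]\label{cor}
In the setting of Theorem~\ref{thm}, let $\theta=2\pi j+\vartheta$ with $j\in\Z$ and $|\vartheta|<\pi$. Then the Gibbs state of $H_N(0)-2\theta\mathcal P/L$ (any ground state if $T=0$) satisfies
\[
\Big|\frac LN\langle\mathcal P\rangle-2\pi j\Big|\le\frac{2\pi\eps|\vartheta|}{\pi-|\vartheta|}\,.
\]
\end{corollary}

A normal fluid would have $L\langle\mathcal P\rangle/N=\theta$. The case $j=0$ is the Hess--Fairbank effect.

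\begin{remark}
The theorem is false for $V=0$, since an arbitrarily shallow but sufficiently wide well in $U$ has an exponentially localized ground state. We do not treat hard cores, we do not show that $\rho_s$ equals $\rho$ exactly when $T=U=0$, and our temperatures are well below the critical one, which is of order $\rho^{2/3}$.
\end{remark}

The proof starts from the formula $e^{-\beta(F_N(\varphi)-F_N(0))}=\E\, e^{\ii\varphi\mathcal W}$ of Pollock and Ceperley~\cite{PolCep}, where $\mathcal W$ is the winding number of the Feynman--Kac paths. If particles take each other's places along a loop around the torus, their unlabeled positions are unchanged, while their total displacement increases by $Le_1$. We show that a sufficiently random choice of the loop changes the law of the particles very little, which forces the winding to fluctuate.

Hiding a shift of Gaussian particles along a random path is an idea of Peres and Sly~\cite{PerSly}. It relies on the unpredictable paths of~\cite{BPP,HagMos}, which were used to prove long range order in~\cite{AMMSS,GarSpe}. In Section~\ref{sec:loops} we construct such loops, with a sharp intersection bound and in the presence of obstacles. In Section~\ref{sec:winding} we apply them to independent particles. Section~\ref{sec:apriori} contains local bounds for the interacting gas which are uniform in the volume. In Section~\ref{sec:LB} we extract independent particles from the gas and prove the lower bound in~\eqref{eq:main}. The upper bound and Corollary~\ref{cor} are proved in Section~\ref{sec:UB}.

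In Sections~\ref{sec:loops}, \ref{sec:winding} and~\ref{sec:LB}, distances and balls refer to the maximum norm.

\section{Random loops}\label{sec:loops}

Let $\Z_\sL=\Z/\sL\Z$ and consider the tube $\cT=\Z_\sL\times\{0,\dots,w-1\}^2\subset\Z_\sL^3$. Given $\eta\in(0,1)$, let $D=\lceil1/\eta\rceil$. For $t\in\{0,\dots,\sL-1\}$ put $\underline t=D\lfloor t/D\rfloor$. A \emph{loop} is a set $\gamma=\{(t,y(t)):t\in\Z_\sL\}\subset\cT$ such that $y(t)=y(\underline t)$ and $|y(t+1)-y(t)|\le1$ for all $t\in\Z_\sL$.

\begin{lemma}[Loops avoiding obstacles]\label{lem:loops}
For every $\eta\in(0,1)$ there is a $C_*\ge1$ such that the following holds for large $\sL$ and $\sL^{1/3}\le w\le\sL^{2/3}$. There are an integer $h\in[\log\sL,w]$ and a family of at most $C_*^h$ subsets of $\cT$, called \emph{witnesses}, such that:
\begin{enumerate}[label=(\roman*)]
\item Every witness has $h$ points, and at most $\sqrt r$ of them lie in any ball of radius $r\ge1$.
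\item If $B\subset\cT$ contains no witness, there is a random loop avoiding $B$ such that two independent copies $\gamma,\gamma'$ satisfy
\begin{equation}\label{eq:EIT}
\E\prod_{z\in\gamma\cap\gamma'}(1+\lambda_z)\le\exp\Big(\frac{1+\eta}{w^4}\sum_{z\in\cT}\lambda_z\Big)\qquad\text{whenever }0\le\lambda_z\le C_*^{-1}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Take $g$ large depending on $\eta$, and define
\[
g_i=2^ig,\qquad r_0=g,\qquad a_i=g_ir_i,\qquad l_i=g_i^2r_i,\qquad r_{i+1}=g_i^3r_i .
\]
Then $\log r_i$ is of order $i^2$ for large $i$. Let $I$ be the largest index with $r_I\le w^{0.9}$, let $h=2^I$, and redefine $l_I=w^{1.1}$. For large $\sL$ we have $\log\sL\le h\le w$ and $a_{I-1}\ge w^{0.8}$. Hence
\begin{equation}\label{eq:scales}
l_0+\sum_{i<I}l_{i+1}a_i^{-2}\le C_\eta .
\end{equation}

\medskip
\textit{Step 1: Witnesses.} We use a standard hierarchical decomposition, compare~\cite{DRS,Rath}. A tree of level $0$ with root $z$ is the set $\{z\}$. A tree of level $i+1$ with root $z$ is the union of two trees of level $i$ with roots $z$ and $z'$, where $r_i<|z-z'|\le r_{i+1}/10$. The witnesses are the trees of level $I$ in $\cT$.

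By induction, a tree of level $i$ lies within distance $r_i/5$ of its root. Thus the two halves of a tree of level $i+1$ are more than $r_i/2$ apart. So a witness has $h$ points, and a ball of radius $r<r_i/4$ contains at most $2^i$ of them. As $r_i\ge4^{i+2}$, this gives (i). The number of witnesses is at most $\sL w^2\prod_{i<I}r_{i+1}^{3\cdot2^{I-i-1}}\le C_*^h$.

Let $B_0=B$, and let $B_{i+1}$ be the set of $z\in B_i$ for which some $z'\in B_i$ satisfies $r_i<|z-z'|\le r_{i+1}/10$. Every point of $B_i$ is the root of a tree of level $i$ contained in $B$, so $B_I=\emptyset$. The set $B_i\setminus B_{i+1}$ splits into \emph{islands} of diameter at most $r_i$, at mutual distances larger than $r_{i+1}/10$. We mark one point in each island.

\medskip
\textit{Step 2: The loop without obstacles.} This is a variant of~\cite{HagMos}. For each $i\le I$, fix knots on $\R/\sL\Z$ with spacings in $[l_i,2l_i]$. For $i<I$, let $\xi_i$ interpolate linearly between independent uniform points of $[-a_i,a_i]^2$ attached to the knots. For $i=I$, let $w'=w-4w^{0.9}$. In each of the two coordinates, attach independent uniform points of the circle $\R/2w'\Z$ to the knots, interpolate along shortest arcs, and apply the map $x\mapsto2w^{0.9}+\operatorname{dist}(x,2w'\Z)$. This defines $\xi_I$. By rotation invariance, $\xi_I(t)$ is uniform on a square of side $w'$ for every $t$.

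Put $\xi_{\ge i}=\sum_{j\ge i}\xi_j$ and $y(t)=\lfloor\xi_{\ge0}(\underline t)\rfloor$, rounded in each coordinate. All $\xi_{\ge i}$ have Lipschitz constant at most $4/g+w^{-0.1}\le1/D$, and $\sum_{j<i}a_j\le r_i$. Hence $y$ defines a loop in $\cT$. We call its law $\bP_0$.

Let $z_1,\dots,z_j$ be distinct sites, and let $u$ be the distance from the first coordinate of $z_j$ to the first coordinates of the others. If $u>5l_i$, the two knots of level $i$ used at $z_j$ are not used at the other sites. For $i<I$ the density of $\xi_i(t)$ is at most $a_i^{-2}$. Therefore
\begin{equation}\label{eq:predict}
\bP_0(z_j\in\gamma\mid z_1,\dots,z_{j-1}\in\gamma)\le
\begin{cases}a_i^{-2}&\text{if }u>5l_i,\ i<I,\\ (w')^{-2}&\text{if }u>5l_I\text{ or }j=1.\end{cases}
\end{equation}

\medskip
\textit{Step 3: Avoiding the islands.} We now sample $\xi_I,\xi_{I-1},\dots,\xi_0$ successively. Given the higher levels, we condition $\xi_i$ on the constraints $|\xi_{\ge i}(t_0)-y_0|>4r_i$, for all marked points $(t_0,y_0)$ of islands of level $i$. For $|t-t_0|\le r_i$ we have $|y(t)-\xi_{\ge i}(t_0)|\le3r_i$, so the resulting loop avoids $B$.

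A constraint is void unless $|\xi_{\ge i+1}(t_0)-y_0|\le2a_i$. If two constraints which are not void involved a common knot, their marked points would be within distance $8l_i<r_{i+1}/10$, which is impossible. So they involve disjoint pairs of knots. Each is violated with probability at most $(8r_i)^2a_i^{-2}=64g_i^{-2}$. The event $\{z_1,\dots,z_j\in\gamma\}$ depends on at most $2j$ knots of each level. Removing the conditioning at the levels $0,1,\dots,I-1$ in turn, we get
\[
\bP(z_1,\dots,z_j\in\gamma)\le\prod_{i\ge0}(1-64g_i^{-2})^{-2j}\ \bP_0(z_1,\dots,z_j\in\gamma).
\]

The left side of~\eqref{eq:EIT} equals
\[
\sum_{j\ge0}\frac1{j!}\sum_{z_1,\dots,z_j\text{ distinct}}\lambda_{z_1}\cdots\lambda_{z_j}\,\bP(z_1,\dots,z_j\in\gamma)^2 .
\]
We sum over $z_j,z_{j-1},\dots$ successively. For a fixed first coordinate of $z_j$, the conditional probabilities in~\eqref{eq:predict} add up to at most one, so their squares add up to at most the largest of them. By~\eqref{eq:scales} and~\eqref{eq:predict}, for $g$ large the whole sum is at most
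\[
\sum_{j\ge0}\frac1{j!}\prod_{i=0}^{j-1}(x+ix')=(1-x')^{-x/x'},\qquad x=\frac{1+\eta/2}{w^4}\sum_z\lambda_z,\quad x'=C_\eta\max_z\lambda_z .
\]
This is at most the right side of~\eqref{eq:EIT} if $C_*$ is large.
\end{proof}

\section{Winding of independent particles}\label{sec:winding}

Given $\sigma>0$ and an integer $A_1\ge2$, let $p$ be the probability on $\{\zeta\in\Z^3:|\zeta|\le A_1\}$ proportional to $\exp(-\zeta\cdot\zeta/2\sigma^2)$. Suppose that each site $z\in\cT\setminus B$ carries $m_z$ particles. Particle $j$ jumps from its site $z_j$ to $z_j+\zeta_j\in\Z_\sL^3$, where the $\zeta_j$ are independent with law $p$. We denote by $\sn$ the family of occupation numbers after the jumps, and by
\[
J=\frac1\sL\sum_j\zeta_j\cdot e_1
\]
the flux along the tube. Note that $\sn$ determines $J$ modulo $1$.

\begin{proposition}[The flux is not determined by the final positions]\label{prop:winding}
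Let $\eps,c_1\in(0,1)$ and $q\ge1$. There exist $R,\eta\in(0,1)$ and $\sigma\ge\sqrt q$ such that the following holds if $A_1$ and $m$ are large, and then $\sL$ is large. Let $w=\lceil(\sL/(m\sigma^2R))^{1/2}\rceil$. Assume that $B$ contains no witness, that $c_1m\le m_z\le m$ for all $z\in\cT\setminus B$, and that $m_z<m$ for at most $\eta|\cT|$ of these sites. Then
\begin{equation}\label{eq:winding}
\E\,\big|\E[e^{\ii\varphi J}\mid\sn]\big|^q\le\exp\Big(-(1-2\eps)\frac{q\varphi^2}{2R}\Big)\qquad\text{for all }|\varphi|\le\pi.
\end{equation}
\end{proposition}

\begin{proof}
\textit{Step 1: Almost Gaussian laws.} Let $G_c$ be the probability on $c+\Z$ proportional to $e^{-RJ^2/2}$. By Poisson summation, its characteristic function satisfies
\[
|\widehat G_c(\varphi)|=e^{-\varphi^2/2R}\,\frac{|S(\varphi)|}{|S(0)|},\qquad S(\varphi)=\sum_{j\in\Z}e^{-2\pi j(\pi j+\varphi)/R}e^{2\pi\ii jc}.
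\]
Let $R$ be small. On $[-1,1]$ the function $\log|S|$ is even and has second derivative at most $1$. For $1\le|\varphi|\le\pi$ we have $|S(\varphi)/S(0)|\le3$. We can therefore fix $R\le\eps/8$ such that
\begin{equation}\label{eq:gauss}
|\widehat G_c(\varphi)|\le e^{-\varphi^2/2R+2\varphi^2}\le e^{-(1-\eps/2)\varphi^2/2R}\qquad\text{for all }c\text{ and }|\varphi|\le\pi .
\end{equation}

We claim that there is a $\delta>0$ such that, for every probability $Q$ on a coset of $\Z$ and every $a\in\R$,
\begin{equation}\label{eq:claim}
\sum_J\big|Q(J-1)-e^{R(J-a)}Q(J)\big|\le\delta\quad\Longrightarrow\quad|\widehat Q(\varphi)|\le e^{-(1-\eps)\varphi^2/2R}\ \text{ for }|\varphi|\le\pi .
\end{equation}
By translation we may take $a=1/2$. Consider counterexamples $(Q_i,\varphi_i)$ with $\delta_i\to0$. The bounds $\sum_Je^{R(J-1/2)}Q_i(J)\le1+\delta_i$ and $Q_i(J\le-M-1)\le\delta_i+e^{-RM}$ give tightness. Along a subsequence, $Q_i$ thus converges to some $G_c$, and $\varphi_i\to\varphi$. If $\varphi\ne0$, this contradicts~\eqref{eq:gauss}. If $\varphi=0$, we apply Fatou's lemma to
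\[
\varphi_i^{-2}\big(1-|\widehat Q_i(\varphi_i)|^2\big)=\sum_{J,J'}Q_i(J)Q_i(J')\frac{1-\cos(\varphi_i(J-J'))}{\varphi_i^2}.
\]
It shows that $G_c$ has variance at most $(1-\eps)/R$, which again contradicts~\eqref{eq:gauss}. This proves~\eqref{eq:claim}. We may assume that $\delta\le\eps e^{-q\pi^2/2R}$.

\medskip
\textit{Step 2: Shifting along a loop.} Let $\tilde p$ be defined like $p$, with $A_1-1$ in place of $A_1$. Take the random loop of Lemma~\ref{lem:loops}, with sites $z(t)$ and steps $u_t=z(t+1)-z(t)$. At each site $z(t)$ choose a particle $j_t$ uniformly, and let $\xi_t$ be independent with law $\tilde p$. We define two laws of the jumps by
\[
(-)\quad\zeta_{j_t}=\xi_t,\qquad\qquad(+)\quad\zeta_{j_t}=u_t+\xi_{t+1},
\]
the other jumps being independent with law $p$. Both choices give the same $\sn$, and $J$ is larger by exactly one in the second. Hence their densities $\Lambda_\pm$ with respect to the original law satisfy
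\begin{equation}\label{eq:shift}
\E\,\Lambda_+f(\sn,J)=\E\,\Lambda_-f(\sn,J+1)\qquad\text{for all }f .
\end{equation}

For $|u|,|u'|\le1$ let $\mathcal I(u,u')=\sum_\zeta\tilde p(\zeta-u)\tilde p(\zeta-u')/p(\zeta)$. For two independent choices of the loop and of the particles,
\[
\E\Lambda_+^2=\E\prod_{t:\,j_t=j_t'}\mathcal I(u_t,u_t'),\qquad\E\Lambda_-^2=\E\prod_{t:\,j_t=j_t'}\mathcal I(0,0).
\]
Completing the square shows that $\mathcal I(u,u')\to e^{u\cdot u'/\sigma^2}$ as $A_1\to\infty$. So for $\sigma$ large and then $A_1$ large,
\[
\mathcal I(0,0)\le1+\frac{\eta}{\sigma^2},\qquad\mathcal I(e_1,e_1)\le1+\frac{1+\eta}{\sigma^2},\qquad\mathcal I(u,u')\le1+\frac4{\sigma^2},
\]
and $\zeta\cdot e_1$ has variance at most $(1+\eta)\sigma^2$ under $p$. At a common site $z$ of the two loops, the same particle is chosen with probability $1/m_z$. Also $u_t=u_t'=e_1$ outside a deterministic set of at most $2\eta\sL$ values of $t$. Since $w^{-4}|\cT|/(m\sigma^2)\le R$, the bound~\eqref{eq:EIT} gives, for large $m$,
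\begin{equation}\label{eq:second}
\E\Lambda_+^2\le e^{R+C\eta},\qquad\E\Lambda_-^2\le e^{C\eta},
\end{equation}
where $C$ depends only on $c_1$. In particular $\|\Lambda_--1\|_2\le C\sqrt\eta$.

\medskip
\textit{Step 3: Conclusion.} The jumps are bounded and symmetric, and there are at most $m\sL w^2$ of them. So for fixed $t$ we have $\log\E e^{tJ}-\frac{t^2}2\operatorname{Var}J\to0$ as $\sL\to\infty$, and $\operatorname{Var}J\le(1+2\eta)/R$ for large $\sL$. Thus $\Lambda_0=e^{RJ}/\E e^{RJ}=e^{R(J-a)}$ satisfies $\E\Lambda_0^2\le e^{R+C\eta}$. By~\eqref{eq:shift},
\[
\E\Lambda_+\Lambda_0=e^R\,\E\Lambda_-\Lambda_0\ge e^R(1-C\sqrt\eta).
\]
Together with~\eqref{eq:second}, this gives $\|\Lambda_+-\Lambda_0\|_2^2\le C\sqrt\eta$. Let $Q_\sn$ be the conditional law of $J$ given $\sn$. Using~\eqref{eq:shift} again,
\[
\E\sum_J\big|Q_\sn(J-1)-e^{R(J-a)}Q_\sn(J)\big|\le\|\Lambda_--1\|_1+\|\Lambda_+-\Lambda_0\|_1\le C\eta^{1/4}.
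\]
Choose $\eta$ so that this is at most $\delta^2$. Then~\eqref{eq:claim} applies to $Q_\sn$ with probability at least $1-\delta$. With $x=(1-\eps)q\varphi^2/2R$, the left side of~\eqref{eq:winding} is at most
\[
(1-\delta)e^{-x}+\delta\le e^{-x}(1+\delta xe^x)\le e^{-(1-\eps)x}.\qedhere
\]
\end{proof}

\section{A priori bounds}\label{sec:apriori}

From now on, $c$ and $C$ denote positive constants depending only on $V$. The density is small, $L$ is large depending on $\rho$, and $o(1)$ refers to $\rho\to0$. We put
\[
\ell=K\mu^{-1/2},\qquad n=\rho\ell^3,
\]
where $K\ge1$ depends only on $V$ and is fixed in Lemma~\ref{lem:density}. Note that $n\to\infty$ as $\rho\to0$. After adding a constant to $U$ and taking $\kappa$ small, we may assume that
\[
0\le U\le2\kappa\mu\le\ell^{-2},\qquad10\ell^2\le\beta<\infty .
\]
All estimates are uniform in $U$ and $\beta$, so the case $T=0$ follows by letting $\beta\to\infty$ at fixed $L$. We write $F_M=F_M(0)$ for the free energy of $M$ particles in $\Omega$, and $Z_N=e^{-\beta F_N}$.

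\subsection{Local density}
On the bosonic Fock space, let $\cK$ be the kinetic energy, $\cN(f)=\sum_jf(x_j)$, $\cN_Q=\cN(\1_Q)$ and $\cN=\cN_\Omega$.

Let $Q$ be the torus, or a Neumann cube of side at least $\mu^{-1/2}$. Divide it into boxes $Q_\alpha$ of side $d_1$ as in~\eqref{eq:input2}, and put $x_\alpha=\cN_{Q_\alpha}/(\rho d_1^3)$. We have $x^k\ge1+k(x-1)+(x-1)^2$ for $x\ge0$. Moreover $E(j,d_1)/j$ is non-decreasing in $j$, since $V\ge0$, which takes care of $x_\alpha>10$. Hence~\eqref{eq:input2} gives
\begin{equation}\label{eq:boxes}
\cK+W\ge\frac{b\mu}{k!}\Big(k\cN-(k-1+o(1))\rho|Q|+\rho d_1^3\sum_\alpha\min\{(x_\alpha-1)^2,1\}\Big).
\end{equation}
Using this with $\rho$ replaced by a large multiple of $\rho$, we get for every fixed $A$
\begin{equation}\label{eq:stable}
\cK+W\ge A\mu\cN-C_A\mu\rho|Q| .
\end{equation}
As $T\le\mu$, the variational principle for the ideal gas bounds the entropy of any state $\Gamma$ on $Q$ by
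\begin{equation}\label{eq:entropy}
TS(\Gamma)\le\lambda\tr\big((\cK+\mu\cN)\Gamma\big)+C_\lambda\mu^{5/2}|Q|\qquad(\lambda>0).
\end{equation}
Here $\mu^{5/2}=o(\mu\rho)$.

It is convenient to relax the constraint on the particle number. Let $\mu_-=b\mu/(4\,k!)$ and $\mu_+=A_0\mu\ge2\mu_-$. Define $\psi(M)=\mu_+(M-N)$ for $M\le N$ and $\psi(M)=\mu_-(M-N)$ for $M\ge N$. For a bounded potential $\Phi$, set
\[
\bH^\Phi=\cK+\cN(\Phi)+W-\psi(\cN),\qquad\cZ(\Phi)=\tr e^{-\beta\bH^\Phi},\qquad[\Phi]=\sup_x\int_0^{\ell^2}(e^{t\Delta}\Phi)(x)\dd t,
\]
and let $\langle\cdot\rangle_\Phi$ be the Gibbs state of $\bH^\Phi$. By~\eqref{eq:stable}, it is well defined in all cases below.

\begin{lemma}[Density at the healing length]\label{lem:density}
One can choose $K$ and $A_0$, depending only on $V$, such that the following holds for every cube $Q$ of side $\ell$.
\begin{enumerate}[label=(\roman*)]
\item If $A$ is fixed and $\Phi\ge-A\mu$, then $\langle\cN_Q\rangle_\Phi\le C_An$.
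\item If $\Phi\ge0$ and $[\Phi]\le2$, then $\langle\cN_Q\rangle_\Phi\ge cn$.
\item $\cZ(U)\le e^{C\beta\mu n}Z_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step 1: Emptying and refilling a cube.} Let
\[
\cF_\Phi(\Gamma)=\tr\big((\cK+\cN(\Phi)+W)\Gamma\big)-TS(\Gamma).
\]
Let $Q'$ be the cube of side $\ell/2$ concentric with $Q$. Choose $\theta_1^2+\theta_2^2=1$ with $\theta_1=1$ on $Q'$, $\theta_1=0$ outside $Q$ and $|\nabla\theta_i|\le C/\ell$. The isometry $f\mapsto\theta_1f\oplus\theta_2f$ maps a state $\Gamma$ to a state on a product of two Fock spaces, see~\cite{Lewin}. Let $\Gamma_1,\Gamma_2$ be its marginals. The IMS formula, the positivity of $V$ and the subadditivity of the entropy give
\begin{equation}\label{eq:IMS}
\cF_\Phi(\Gamma_1)+\cF_\Phi(\Gamma_2)\le\cF_\Phi(\Gamma)+C\mu\tr(\cN_Q\Gamma).
\end{equation}
If $\Phi\ge0$, then~\eqref{eq:entropy} gives
\begin{equation}\label{eq:inside}
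\cF_\Phi(\Gamma_1)\ge-\mu\tr(\cN_Q\Gamma)-o(\mu n).
\end{equation}

The state $\Gamma_2$ has no particle in $Q'$. We can add to it $j$ particles, all in one smooth orbital supported in the concentric cube of side $\ell/4$. They do not interact with the others and do not change the entropy. If $\Phi\ge0$ and $[\Phi]\le2$, then $\ell^{-3}\int_Q\Phi\le C\ell^{-2}$, so $\cF_\Phi$ increases by at most
\begin{equation}\label{eq:fill}
C_0\,\mu j\,\big(K^{-2}+(j/n)^{k-1}\big),
\end{equation}
with $C_0$ independent of $K$. We fix $K$ so that $4C_0K^{-2}\mu\le\mu_-$.

\medskip
\textit{Step 2: Proof of (i) and (ii), for any fixed $A_0$.} The Gibbs state $\Gamma$ of $\bH^\Phi$ minimizes $\cF_\Phi(\Gamma)-\tr(\psi(\cN)\Gamma)$. Passing from $\Gamma$ to $\Gamma_2$ lowers the expectation of $\psi(\cN)$ by at most $\mu_+\langle\cN_Q\rangle_\Phi$. So~\eqref{eq:IMS} yields $\cF_\Phi(\Gamma_1)\le C\mu\langle\cN_Q\rangle_\Phi$. On the other hand, \eqref{eq:stable} and~\eqref{eq:entropy} give, for any fixed $A'$,
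\[
\cF_\Phi(\Gamma_1)\ge A'\mu\langle\cN_{Q'}\rangle_\Phi-C_{A,A'}\mu n .
\]
Choose the position of $Q'$ so as to maximize $\langle\cN_{Q'}\rangle_\Phi$. Then $\langle\cN_Q\rangle_\Phi\le8\langle\cN_{Q'}\rangle_\Phi$, and (i) follows by taking $A'$ large.

For (ii), add $j=\lfloor n/K^2\rfloor$ particles to $\Gamma_2$. This raises $\psi(\cN)$ by at least $\mu_-j$, and raises $\cF_\Phi$ by at most $\mu_-j/2$. By minimality, \eqref{eq:IMS} and~\eqref{eq:inside}, we get $\mu_-j/2\le C\mu\langle\cN_Q\rangle_\Phi+o(\mu n)$.

\medskip
\textit{Step 3: Proof of (iii).} Tracing out one particle from a bosonic $M$-particle state multiplies its energy by at most $1-1/M$. It multiplies its entropy by at least $1-1/M$, because the entropy of the $j$-particle marginal is concave in $j$ by strong subadditivity~\cite{LieRus}. So $F_M/M$ is non-decreasing. By~\eqref{eq:boxes} and~\eqref{eq:entropy} we have $F_N\ge2\mu_-N$. Hence
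\[
F_M\ge F_N+2\mu_-(M-N)\qquad\text{for }M\ge N.
\]

Let $M_*$ minimize $F_M-\mu_+M/2$ over $0\le M\le N$. Apply Step 1, with $\Phi=U$, to the canonical Gibbs state with $M_*$ particles and to a cube containing at most $n$ particles on average. Write $\Gamma_2=\sum_ip_i\Gamma_{2,i}$, where the state $\Gamma_{2,i}$ has $M_*-i$ particles. Then $\sum_iip_i\le n$, and thus $-\sum_ip_i\log p_i\le1+\log(1+n)\le n$. The numbers
\[
D_i=\cF_U(\Gamma_{2,i})-F_{M_*}+\mu_+i/2
\]
are non-negative by the choice of $M_*$. By~\eqref{eq:IMS} and~\eqref{eq:inside}, $\sum_ip_iD_i\le(C+A_0/2)\mu n$ with $C$ independent of $A_0$. Markov's inequality gives an $i\le3n$ with $D_i\le3(C+A_0/2)\mu n$. Adding $i+j$ particles to $\Gamma_{2,i}$ and using~\eqref{eq:fill}, we obtain
\begin{equation}\label{eq:Mstar}
F_{M_*+j}\le F_{M_*}+(C'+\tfrac32A_0)\mu n\qquad\text{for }0\le j\le\lceil4n\rceil,
\end{equation}
with $C'$ independent of $A_0$. Fix $A_0>2C'$. If $M_*+\lceil4n\rceil\le N$, then~\eqref{eq:Mstar} contradicts the minimality of $M_*$. So~\eqref{eq:Mstar} applies to $j=N-M_*$, and therefore $F_M\ge F_N-C\mu n-\mu_+(N-M)/2$ for $M\le N$. Altogether,
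\[
F_M-\psi(M)\ge F_N-C\mu n+\mu_-|M-N|\qquad\text{for all }M.
\]
Summing over $M$ gives (iii).
\end{proof}

\subsection{Paths}
The Feynman--Kac formula~\cite{Ginibre} represents $Z_N$ as the mass of a positive measure on unordered sets of $N$ paths in $\Omega$, whose set of positions $X_t$ satisfies $X_\beta=X_0$. The free paths have generator $\Delta$, and they are weighted by $\exp(-\int_0^\beta(\cN(U)+W)(X_t)\dd t)$. We denote the normalized measure by $\bP$, and the analogous probability for $\cZ(\Phi)$ by $\bP^\Phi$. Both are invariant under rotations of the time circle. They also have the Markov property: if the circle is cut at finitely many times, then the sets of paths over the different arcs are independent given the sets $X_t$ at these times.

Write $\beta=Pt_*$, where $P$ is an even integer and $5\ell^2\le t_*\le10\ell^2$. Let $G\ge0$ be a function of the paths over $[0,\ell^2]$. Let $\mathsf T_G$ be the operator obtained by inserting $G$ in the Feynman--Kac formula for $e^{-t_*\bH^\Phi}$, written on the time interval $[-2\ell^2,t_*-2\ell^2]$. With $\|\cdot\|_r$ the Schatten norm, we define
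\[
\nn{G}_\Phi=\cZ(\Phi)^{-1/P}\|\mathsf T_G\|_P .
\]
This is subadditive in $G$, and $\nn1_\Phi=1$. It is also monotone in $G$, because $P$ is even and the kernels are non-negative. As in chessboard estimates~\cite{FroLie}, H\"older's inequality for traces and Lemma~\ref{lem:density}(iii) give
\begin{equation}\label{eq:chess}
\E^\Phi G\le\nn G_\Phi,\qquad\E\prod_{i=0}^{P-1}G^{(i)}\le e^{C\beta\mu n}\nn G_U^P,
\end{equation}
where $G^{(i)}$ is $G$ shifted in time by $it_*$.

\begin{lemma}[Exponential moments at a fixed time]\label{lem:davies}
Let $f$ and $Y$ be real symmetric functions of the positions such that, for each particle number, $f$ is Lipschitz and $Y$ is bounded. If $0<t\le\ell^2$ and $|\nabla f|^2+f/t\le Y$, then
\begin{equation}\label{eq:davies}
\|e^fe^{-t\bH^\Phi}\|_r\le\|e^{-t(\bH^\Phi-Y)}\|_r\qquad(r\ge1).
\end{equation}
Consequently,
\begin{equation}\label{eq:davies2}
\nn{e^{f(X_0)}}_\Phi\le\bigg(\frac{\tr e^{-\beta(\bH^\Phi-Y)}}{\cZ(\Phi)}\bigg)^{t/\beta},\qquad
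\E\prod_{i=0}^{P-1}e^{f(X_{it_*})}\le\bigg(\frac{\tr e^{-\beta(H_N(0)-Y)}}{Z_N}\bigg)^{Pt/\beta}.
\end{equation}
\end{lemma}

\begin{proof}
We use Davies' method~\cite{Davies} in a sector with fixed particle number. For $\Psi_u=e^{uf/t}e^{-u\bH^\Phi}\Psi$ and $0<u\le t$,
\[
\tfrac12\partial_u\|\Psi_u\|^2=-\big\langle\Psi_u,\big(\bH^\Phi-f/t-(u/t)^2|\nabla f|^2\big)\Psi_u\big\rangle\le-\langle\Psi_u,(\bH^\Phi-Y)\Psi_u\rangle .
\]
This proves~\eqref{eq:davies} for the operator norm. The same computation applies on the $j$-th antisymmetric tensor power of the sector, with $\bH^\Phi,f,Y$ replaced by their sums over the $j$ factors. So for every $j$, the product of the $j$ largest singular values of $e^fe^{-t\bH^\Phi}$ is at most the corresponding product for $e^{-t(\bH^\Phi-Y)}$. This implies~\eqref{eq:davies} in each sector, see~\cite[Chapter 1]{Simon}. H\"older's inequality, with exponent $\beta/u$ for a factor of duration $u$, then gives~\eqref{eq:davies2}.
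\end{proof}

The next lemma is an analogue for paths of Ruelle's bound on correlation functions~\cite{Ruelle}. Its first step, dropping the interactions of a few particles in the Feynman--Kac formula, follows~\cite{LieSei,NRT-GP}. Let $\bW_t$ be the Wiener measure on paths $[0,t]\to\Omega$, with Lebesgue measure for the starting point. We write $\sum^{\ne}$ for a sum over ordered tuples of distinct paths.

\begin{lemma}[Correlations of paths]\label{lem:ruelle}
Let $\Phi\ge0$ and $0<t\le\ell^2$. Let $z_1,\dots,z_j\in\Omega$ be points, called anchors, of which at most $n$ (counted with multiplicity) lie in any cube of side $\ell$. Then for every function $g\ge0$ of $j$ paths over $[0,t]$,
\[
\nn{{\textstyle\sum^{\ne}}g(\omega_1,\dots,\omega_j)}_\Phi\le(C\rho)^j\int g\,\prod_{i=1}^je^{(|\omega_i(0)-z_i|+|\omega_i(t)-z_i|)/\ell}\dd\bW_t^{\otimes j}.
\]
\end{lemma}

\begin{proof}
Let $h_x=e^{\ell^2\Delta}\delta_x$. During the interval $[-\ell^2,t+\ell^2]$, drop all potentials that involve one of the $j$ selected particles, and use $\psi(M)\le\psi(M-j)+j\mu_+$. This bounds the kernel of $\mathsf T_G$, for $G=\sum^{\ne}g$, by the kernel of
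\[
C^j\int g\ e^{-(t_*-3\ell^2-t)\bH^\Phi}\prod_ia^*(h_{\omega_i(t)})\ e^{-(t+2\ell^2)\bH^\Phi}\prod_ia(h_{\omega_i(0)})\ e^{-\ell^2\bH^\Phi}\dd\bW_t^{\otimes j}.
\]
Since $t_*-3\ell^2-t\ge\ell^2$, by H\"older's inequality it suffices to show that
\begin{equation}\label{eq:ann}
\Big\|\prod_ia(h_{x_i})\,e^{-\ell^2\bH^\Phi}\Big\|_{\beta/\ell^2}\le(C\rho)^{j/2}\cZ(\Phi)^{\ell^2/\beta}\prod_ie^{|x_i-z_i|/\ell}.
\end{equation}

Let $f_i=n^{-1}e^{-|\cdot-z_i|/\ell}$ and $f=\sum_if_i$. Then $f\le C$, $|\nabla f|\le f/\ell$ and $\rho\int f\le Cj$. We have $\int h_x=1$ and $h_x\le C\rho e^{|x-z_i|/\ell}f_i$. By the Cauchy--Schwarz inequality,
\[
\prod_ia^*(h_{x_i})\prod_ia(h_{x_i})\le\prod_i\cN(h_{x_i})\le(C\rho)^je^{\cN(f)}\prod_ie^{|x_i-z_i|/\ell}.
\]
By~\eqref{eq:davies}, $\|e^{\cN(f)/2}e^{-\ell^2\bH^\Phi}\|_{\beta/\ell^2}\le\cZ(\Phi-\tilde f)^{\ell^2/\beta}$ with $\tilde f=C\ell^{-2}f$. The function $\tilde f$ varies by a bounded factor on each cube of side $\ell$. So Lemma~\ref{lem:density}(i) gives
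\[
\log\frac{\cZ(\Phi-\tilde f)}{\cZ(\Phi)}=\beta\int_0^1\langle\cN(\tilde f)\rangle_{\Phi-\lambda\tilde f}\dd\lambda\le C\beta\rho\int\tilde f\le C\beta\ell^{-2}j .
\]
This proves~\eqref{eq:ann}.
\end{proof}

We can now pass from averages over cubes of side $\ell$ to a pointwise lower bound on the density.

\begin{lemma}[Cost of a repulsive potential]\label{lem:harnack}
If $\Phi\ge0$ is bounded and $[\Phi]\le1$, then
\[
\cZ(U+\Phi)\le\cZ(U)\exp\Big(-c\beta\rho\int_\Omega\Phi\Big).
\]
\end{lemma}

\begin{proof}
By integration over $\lambda\in[0,1]$, it suffices to show that the one-body density $\varrho$ of $\langle\cdot\rangle_{\Phi'}$, with $\Phi'=U+\lambda\Phi$, satisfies $\varrho(x)\ge c\rho$ for almost every $x$. Note that $\Phi'\ge0$ and $[\Phi']\le2$.

Consider the paths over $[0,\ell^2]$. Let $\mathcal J$ be the set of those which start in the cube of side $\ell$ centered at $x$ and whose displacement, lifted to $\R^3$, is at most $A\ell$. By Lemma~\ref{lem:density}(ii), and by Lemma~\ref{lem:ruelle} with $j=1$ for the paths with larger displacement, we can fix $A$ depending only on $V$ such that $\E^{\Phi'}|\mathcal J|\ge cn$.

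Given the other paths and its own lifted endpoints, a path $\omega$ has density proportional to $e^{-\mathcal U}$ with respect to the Brownian bridge. Here $\mathcal U\ge0$ is the time integral of all the potentials involving this path. The normalizing constant is at most one, so the density is at least $e^{-\mathcal U}$. For $\omega\in\mathcal J$, the position of the bridge at time $\ell^2/2$ has density at least $c\ell^{-3}$ at $x$. Let $\mathcal U_x(\omega)$ be the mean of $\mathcal U$ over the bridge conditioned to be at $x$ at that time. By Jensen's inequality,
\[
\varrho(x)\ge c\ell^{-3}\,\E^{\Phi'}\sum_{\omega\in\mathcal J}e^{-\mathcal U_x(\omega)}\ge c\ell^{-3}\,\E^{\Phi'}|\mathcal J|\,\exp\bigg(-\frac{\E^{\Phi'}\sum_{\omega\in\mathcal J}\mathcal U_x(\omega)}{\E^{\Phi'}|\mathcal J|}\bigg).
\]

On each quarter of $[0,\ell^2]$, the conditioned bridge has a bounded density with respect to a Brownian motion run from the pinned end of that quarter. Hence $\Phi'$ contributes at most $C[\Phi']\le C$ to $\mathcal U_x(\omega)$. For the interaction we use Lemma~\ref{lem:ruelle} with $j=k$ and all anchors at $x$. It bounds the expectation of the total contribution of $V$ by $C\rho^k\ell^3\cdot\ell^2\|V\|_{L^1}\le Cn$, the exponential weights being absorbed by the Gaussian tails. Thus the exponent above is bounded, and $\varrho(x)\ge c\rho$.
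\end{proof}

\section{Lower bound}\label{sec:LB}

Let $0<\eps<1/10$. We prove the lower bound in~\eqref{eq:main} with $C\eps$ in place of $\eps$. Let $c_0\in(0,1)$ be the constant, depending only on $V$, which is fixed in Step 1 of the proof of Lemma~\ref{lem:bad}. Put $\eps_0=\min\{\eps,c_0/2\}$. The remaining parameters are chosen in the following order:
\begin{itemize}
\item a large integer $q\ge\eps^{-2}$;
\item $R,\eta,\sigma$ and a large $A_1$ from Proposition~\ref{prop:winding} with $c_1=c_0/2$, and $C_*$ from Lemma~\ref{lem:loops};
\item a large $\nu_0$, a small $\kappa$, and a large $A_2\ge10A_1$;
\item a small $\rho$, and finally a large $N$.
\end{itemize}

We divide $\Omega$ into cells $C_z=d(z+[0,1)^3)$, $z\in\Z_\sL^3$, where $\sL=L/d$ is an integer and $\nu=\rho d^3\in[\nu_0,2\nu_0]$. We set $m=\lfloor(1-4\eps)\nu\rfloor$, take $w$ as in Proposition~\ref{prop:winding}, and fix $M=\lfloor\sL/w\rfloor^2$ disjoint translates of $\cT$. We divide the time circle into slabs of duration $\tau=qs$, where $t_*/\tau$ is an integer and
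\begin{equation}\label{eq:s}
1-2q^{-1/2}\le\frac{\sigma^2d^2}{2s}\le1-q^{-1/2}.
\end{equation}
This is possible because $d/\ell\to0$ as $\rho\to0$.

\subsection{Extraction of independent particles}
We describe the construction in the slab $[0,\tau]$. It is repeated in every slab, with independent auxiliary randomness.

Lift a path $\omega$ to $\R^3$, and encode it by $x=\omega(0)\in C_z$, $y=\omega(s)$, $x'=\omega(\tau)$ and the difference $\tilde\omega$ between $\omega$ and the piecewise linear interpolation of these three points. Under the Wiener measure, given $x,x',\tilde\omega$, the point $y$ has a Gaussian density $g$ with mean $\bar y=x+(x'-x)/q$ and variance $v=2s(1-1/q)$ per coordinate. Let $r(\omega)=d^{-1}\sup_t|\omega(t)-x|$. We call $\omega$ \emph{tame} if $r(\omega)\le A_2$, and \emph{wild} otherwise.

\medskip
\textit{Acceptance.} Let $p_z=d^{-3}\sum_\zeta p(\zeta)\1_{C_{z+\zeta}}$ and $\alpha_0(x,x')=\inf_{\{p_z>0\}}g/p_z\le1$. We \emph{accept} each path independently with probability
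\[
\alpha(\omega)=\alpha_0(x,x')\,\frac{p_z(y)}{g(y)}\,\1\big(|x'-x|+\|\tilde\omega\|_\infty\le A_2d/2\big)\exp\Big(\int_0^\tau U(\omega(t))\dd t-\frac\tau{\ell^2}\Big)\le1 .
\]
An accepted path is tame, and it stays tame if $y$ is moved within the support of $p_z$. By~\eqref{eq:s}, $v-\sigma^2d^2\ge sq^{-1/2}$. Comparing the two Gaussian exponents gives, for large $A_1$,
\[
1-\alpha_0\le-\log\alpha_0\le Cq^{-1/2}+C\,\frac{|\bar y-x|^2+d^2}{v-\sigma^2d^2}\,.
\]
The Wiener mean of $|\bar y-x|^2+d^2$ is at most $Cs/q$, because $\sigma^2\ge q$. So for $A_2$ large and $\rho$ small, and for every starting point,
\begin{equation}\label{eq:reject}
\text{the Wiener mean of }1-\alpha\text{ is at most }Cq^{-1/2}.
\end{equation}

Order the paths lexicographically by their starting points. In each cell, we call \emph{active} the first $m$ accepted paths starting there, or all of them if there are fewer. Let $\mathscr F_0$ be generated by the acceptance decisions, the data $x,x',\tilde\omega$ of all paths, and the points $y$ of the inactive paths, in all slabs. Given $\mathscr F_0$, the slabs are independent. By the choice of $\alpha$, the points $y_j$ of the active paths, which start in the cells $C_{z_j}$, have conditional law proportional to
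\[
e^{-\int_0^\tau W(X_t)\dd t}\prod_jp_{z_j}(y_j)\dd y_j .
\]

\textit{Slots.} Define $\zeta_j$ by $y_j\in C_{z_j+\zeta_j}$. A cell contains at most $m_1=m(2A_1+1)^3$ of the points $y_j$. List them in the order of their paths, and complete the list to length $m_1$ with independent uniform points of the cell. The entries of the list are the \emph{slots} of the cell, and the added ones are called empty. The $y_j$ can be recovered from the $\zeta_j$ and the slots. Since each $p_z$ is constant on cells, the joint law of the $\zeta_j$ and the slots, given $\mathscr F_0$, is proportional to
\begin{equation}\label{eq:joint}
e^{-\int_0^\tau W(X_t)\dd t}\prod_jp(\zeta_j)\times(\text{Lebesgue measure for the slots}).
\end{equation}
A \emph{variant} of an active path is obtained by replacing its point $y$ by any slot in the support of $p_z$. The only variant of an inactive path is the path itself.

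\medskip
\textit{Bad cells.} Let $B\subset\Z_\sL^3$ be the set of sites $z$ for which at least one of the following occurs.
\begin{enumerate}[label=(B\arabic*)]
\item Fewer than $c_0\nu$ paths start in $C_z$.
\item At least $\eps_0\nu$ tame paths starting in $C_z$ are not accepted.
\item A wild path $\omega$ starts within distance $10\,r(\omega)d$ of $C_z$.
\item Two tame paths starting within distance $5A_2d$ of $C_z$ have variants which differ at time $s$, and which are within distance $R_0$ of each other at some time.
\end{enumerate}
A tube has a \emph{defect of type I} if $B$ contains one of its witnesses. It has a \emph{defect of type II} if more than $\eta|\cT|$ of its cells contain fewer than $(1-3\eps)\nu$ points of $X_0$. An active path is \emph{free} if it starts in a cell $C_z$ with $z\notin B$, in a tube without defects. All these notions depend only on $\mathscr F_0$ and the slots, and not on the $\zeta_j$. Let $\mathscr F$ be generated by $\mathscr F_0$, the slots, and the $\zeta_j$ of the active paths which are not free, in all slabs.

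\begin{lemma}[Decoupling]\label{lem:decouple}
Given $\mathscr F$, the $\zeta_j$ of the free paths of all slabs are independent with law $p$. In each tube without defects they satisfy the assumptions of Proposition~\ref{prop:winding}. Let $\sn_\cT$ and $J_\cT$ be the corresponding occupation numbers and flux in the slab $[0,\tau]$. Then $X_s$ and
\[
\frac1L\sum_\omega(\omega(s)-\omega(0))\cdot e_1-\sum_\cT J_\cT
\]
are determined by $\mathscr F$ and the $\sn_\cT$.
\end{lemma}

\begin{proof}
Change $\zeta_j$ for one free path starting in $C_z$, keeping the slots and the other $\zeta_i$ fixed at arbitrary values. This replaces some active paths starting within distance $A_2d$ of $C_z$ by other variants. These variants stay within distance $2A_2d$ of $C_z$. Since (B3) fails at $z$, any path coming within distance $R_0$ of one of them is tame and starts within distance $4A_2d$ of $C_z$. Distinct paths never use the same slot, so this is excluded by the failure of (B4). Hence the changed paths do not interact, either before or after the change. The weight in~\eqref{eq:joint} is therefore independent of the free $\zeta_j$, which proves the first claim.

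If $z\notin B$, then all paths starting in $C_z$ are tame, and fewer than $\eps_0\nu$ of them are not accepted. So the number $m_z$ of active paths is at least $c_0m/2$, and it equals $m$ if $C_z$ contains at least $(1-3\eps)\nu$ points of $X_0$. This is the second claim.

Finally, $\mathscr F$ and the $\sn_\cT$ determine which slots are occupied, and hence $X_s$. For an active path, $y_j-x_j-d\zeta_j$ is the position of its slot relative to the corner of its cell, minus the same quantity for $x_j$. The sum of these vectors is determined by $\mathscr F_0$ and the set of occupied slots.
\end{proof}

\subsection{Defects are rare}
We call $S\subset\Z_\sL^3$ \emph{sparse} if every ball of radius $r\ge1$ contains at most
\[
\Sigma(r)=8\sqrt r+(d/\ell)r^2
\]
points of $S$. A ball of radius $r$ meets at most $8+8r^2/w^2$ tubes. By Lemma~\ref{lem:loops}(i), a union of witnesses from distinct tubes is therefore sparse when $L$ is large.

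\begin{lemma}[Peierls bound for sparse sets]\label{lem:bad}
Let $\delta=1/(2C_*)$. The parameters can be chosen so that, for every sparse set $S$,
\[
\nn{\bP(S\subset B\mid\text{paths})}_U\le\delta^{|S|}.
\]
\end{lemma}

\begin{proof}
If $S\subset B$, then one of (B1)--(B4) occurs on a subset of size at least $|S|/4$. Subsets of sparse sets are sparse. So it suffices to prove the bound for each of the four events separately, with $\delta$ replaced by $\delta'=(\delta/8)^4$. The anchors below are the centers of the cells of $S$, each repeated at most $\nu$ times. A cube of side $\ell$ contains at most $C\nu\ell/d\le n$ of them, so Lemma~\ref{lem:ruelle} applies.

\medskip
\textit{Step 1: (B1).} Let $\phi=\sum_{z\in S}\1_{C_z}\prod_{i=1}^3\sin^2(\pi x\cdot e_i/d)$, so that $|\nabla\phi|^2\le C\phi/d^2$. Let $\Phi=\lambda\phi/(2d^2)$, with a small universal constant $\lambda>0$. The kernel of $\int_0^{\ell^2}e^{t\Delta}\dd t$ is at most $C|x|^{-1}e^{-|x|/\ell}$. Summing over dyadic $r\ge1$,
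\[
[\Phi]\le C\lambda\sum_rr^{-1}\Sigma(r)e^{-crd/\ell}\le C\lambda\le1 .
\]
For small $\lambda$, Lemma~\ref{lem:davies} applies with $f=-\lambda\cN(\phi)$, $t=d^2$ and $Y=-\cN(\Phi)$. Together with Lemma~\ref{lem:harnack}, it gives
\[
\nn{e^{-\lambda\cN(\phi)(X_0)}}_U\le\exp\Big(-cd^2\rho\int\Phi\Big)\le e^{-2c_0\lambda\nu|S|},
\]
where the last inequality defines $c_0$. If (B1) occurs on $S$, then $\cN(\phi)(X_0)\le c_0\nu|S|$. We get the bound $e^{-c_0\lambda\nu|S|}$, which suffices for $\nu_0$ large.

\medskip
\textit{Step 2: (B2).} Let $j=\lceil\eps_0\nu\rceil$. Given the paths, the probability that (B2) occurs on $S$ is at most
\[
\prod_{z\in S}\frac1{j!}\sum\nolimits^{\ne}\prod_{i=1}^j(1-\alpha(\omega_i)),
\]
where the sum runs over tame paths starting in $C_z$. For such paths the weights in Lemma~\ref{lem:ruelle} are at most $2$ when $\rho$ is small. By~\eqref{eq:reject} we get the bound
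\[
\big((C\nu q^{-1/2})^j/j!\big)^{|S|}\le\big(Cq^{-1/2}/\eps_0\big)^{j|S|}\le2^{-\eps_0\nu|S|},
\]
provided that $q$ is large depending only on $\eps$ and $V$. This suffices for $\nu_0$ large.

\medskip
\textit{Step 3: (B3).} Take a minimal family of wild paths causing (B3) at all sites of $S$. Each member is the only one to cause it at some site, which we take as its anchor. A path $\omega$ causes (B3) at no more than $\Sigma(12r(\omega))$ sites of $S$. So for $\theta>0$, this family satisfies $1\le e^{-\theta|S|}\prod_\omega e^{\theta\Sigma(12r(\omega))}$. We sum over the possible sets of anchors and apply Lemma~\ref{lem:ruelle}. This gives the bound
\[
e^{-\theta|S|}\Big(1+C\nu\,\mathrm E\big[r^3e^{\theta\Sigma(12r)+Crd/\ell}\,\1(r>A_2)\big]\Big)^{|S|},
\]
where $\mathrm E$ is the Wiener mean. The variable $r$ has Gaussian tails, with constants depending only on $q$ and $\sigma$. Take $e^{-\theta}=\delta'/2$. For $A_2$ large and $d/\ell$ small, the expression in the large parentheses is at most $2$.

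\medskip
\textit{Step 4: (B4).} Choose $S'\subset S$ with mutual distances larger than $20A_2$ and $|S'|\ge|S|/(CA_2^3)$. The events (B4) at different sites of $S'$ involve disjoint sets of paths and of slots.

At time $s$, each of the two variants in (B4) is either at an empty slot, or at the position of an actual tame path, possibly its own. Given the paths and the acceptance decisions, the empty slots are independent and have total intensity at most $m_1d^{-3}$. Integrating them out, we bound the conditional probability of (B4) on $S'$ by $\prod_{z\in S'}G_z$, where
\[
G_z=\sum_{j=2}^4\sum\nolimits^{\ne}g_{z,j}(\omega_1,\dots,\omega_j).
\]
Here $g_{z,j}$ is supported on tame paths starting within distance $6A_2d$ of $C_z$. It is the indicator that $\omega_1$ and $\omega_2$ come within distance $R_0$ after being rerouted through two distinct points at time $s$, summed over the possible choices of these points. The choices are the positions $\omega_i(s)$, with each $\omega_i$, $i\ge3$, being used, and points within distance $7A_2d$ of $C_z$, integrated against $m_1d^{-3}\dd y$.

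Rescale lengths by $\sqrt s$. Then $\rho^j\int g_{z,j}\dd\bW_\tau^{\otimes j}$ is bounded by the mass, under a finite measure independent of $\rho$, of the event that the difference of the two rerouted paths enters the ball of radius $R_0/\sqrt s$. Given its values at the three interpolation times, which are almost surely not zero, this difference consists of two three-dimensional Brownian bridges. So it almost surely avoids the origin. Since $R_0/\sqrt s\to0$, the mass is $o(1)$ by dominated convergence. Lemma~\ref{lem:ruelle} gives the bound $o(1)^{|S'|}$, which suffices for $\rho$ small.
\end{proof}

To treat defects of type II, choose translates $\phi_z$ of a function with $0\le\phi_z\le\1_{C_z}$, $\int\phi_z\ge(1-\eps)d^3$ and $|\nabla\phi_z|\le C/(\eps d)$. Define
\[
Y=\sum_zY_z,\qquad Y_z=\big((1-2\eps)\nu-\cN(\phi_z)\big)_+ .
\]
Then $0\le Y\le N$, and a tube with a defect of type II contributes at least $\eps\nu\eta\sL w^2$ to $Y(X_0)$.

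\begin{lemma}[Most cells have almost full density]\label{lem:typical}
The parameters can be chosen so that, for some $\lambda_0>0$ independent of $L$, $\beta$ and $U$,
\[
\E\exp\Big(\lambda\sum_{i=0}^{P-1}Y(X_{it_*})\Big)\le\exp\big(\tfrac14\eps^2\eta\,\lambda PN\big)\qquad\text{for }0\le\lambda\le\lambda_0 .
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be the canonical Gibbs state of $H_N(0)-\lambda Y/\ell^2$, with expectation $\langle\cdot\rangle$. We use~\eqref{eq:davies2} with $f=\lambda Y$ and $t=\ell^2$, and then the Gibbs variational principle. This bounds the logarithm of the left side by
\[
P\lambda\langle Y\rangle+CP\lambda^2N\ell^2/(\eps d)^2 .
\]
Taking $\lambda_0\le\kappa$ small, it remains to show that $\langle Y\rangle\le\eps^2\eta N/8$.

We have $\cF_U(\Gamma)\le F_N+\kappa\mu N$. So~\eqref{eq:input1} and~\eqref{eq:entropy} give $\langle\cK+W\rangle\le(b/k!+C\kappa+o(1))\mu N$. By~\eqref{eq:boxes}, the expected fraction of boxes $Q_\alpha$ with $x_\alpha<1-\eps$ is at most $(C\kappa+o(1))/\eps^2$.

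Let $\Pi_\alpha$ be the projection which averages the positions of all particles in $Q_\alpha$ over this box. By the Poincar\'e inequality, $\sum_\alpha(1-\Pi_\alpha)\le d_1^2\cK$. Hence the average of $\langle1-\Pi_\alpha\rangle$ over $\alpha$ is at most $C\mu\rho d_1^5\le C\rho^{k-15/8}=o(1)$. For $C_z\subset Q_\alpha$ we have
\[
Y_z\le2\Pi_\alpha Y_z\Pi_\alpha+2\nu(1-\Pi_\alpha).
\]
For independent uniform particles in $Q_\alpha$ with $1-\eps\le x_\alpha\le2$, the variable $\cN(\phi_z)$ has mean at least $(1-2\eps)\nu$ and variance at most $2\nu$. So $Y_z$ has mean at most $\sqrt{2\nu}$, and by monotonicity this also holds for $x_\alpha>2$. The cells not contained in a single box form a fraction $o(1)$ of all cells. Altogether,
\[
\langle Y\rangle/N\le C\nu^{-1/2}+C\kappa\eps^{-2}+o(1),
\]
which is small enough for $\nu_0$ large and $\kappa,\rho$ small.
\end{proof}

\subsection{Proof of the lower bound in Theorem~\ref{thm}}
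For $0\le i<\beta/s$, let $J_i$ be the total lifted displacement of the paths in the direction $e_1$ during $[is,(i+1)s]$, divided by $L$. Let
\[
\chi_i=\big|\E[e^{\ii\varphi J_i}\mid X_{is},X_{(i+1)s}]\big| .
\]
The twist multiplies the Feynman--Kac weight by $\prod_ie^{\ii\varphi J_i}$. By the Markov property, H\"older's inequality and invariance under time rotations,
\[
e^{-\beta(F_N(\varphi)-F_N(0))}=\E\prod_ie^{\ii\varphi J_i}\le\E\prod_i\chi_i\le\E\prod_{i\in q\Z}\chi_i^q .
\]
Let $\mathscr X$ be generated by the sets $X_{j\tau}$ and $X_{j\tau+s}$, $0\le j<\beta/\tau$. By the Markov property again,
\[
\prod_{i\in q\Z}\chi_i=\Big|\E\Big[\prod_{i\in q\Z}e^{\ii\varphi J_i}\,\Big|\,\mathscr X\Big]\Big| .
\]
By Lemma~\ref{lem:decouple}, $\mathscr X$ is contained in the $\sigma$-algebra generated by $\mathscr F$ and the occupation numbers $\sn_\cT$ of all slabs. By Jensen's inequality, conditioning on this larger $\sigma$-algebra can only increase the $q$-th moment. The modulus of the resulting conditional expectation factorizes over the slabs and the tubes without defects, and the factors are independent given $\mathscr F$. Proposition~\ref{prop:winding} therefore gives
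\begin{equation}\label{eq:almost}
e^{-\beta(F_N(\varphi)-F_N(0))}\le e^{-\Theta M\beta/\tau}\,\E\,e^{\Theta\mathsf D},\qquad\Theta=(1-2\eps)\frac{q\varphi^2}{2R},
\end{equation}
where $\mathsf D$ is the number of pairs (slab, tube) with a defect.

Let $\Theta_0=q\pi^2/2R$. We claim that for large $L$,
\begin{equation}\label{eq:defects}
\E\,e^{\Theta_0\mathsf D}\le e^{\eps\Theta_0M\beta/\tau}.
\end{equation}
Let $\mathsf D_{\rm I}$ and $\mathsf D_{\rm II}$ count the defects of each type in the $P$ slabs which start at multiples of $t_*$. Let $\Theta_1=2\Theta_0t_*/\tau$, which is bounded uniformly in $L$ and $\beta$. By H\"older's inequality and time rotations, it suffices to bound $\E e^{\Theta_1\mathsf D_{\rm I}}$ and $\E e^{\Theta_1\mathsf D_{\rm II}}$ by the right side of~\eqref{eq:defects}.

For type I we sum, in each of these slabs, over the set of tubes with a defect and over one witness in each of them. By Lemma~\ref{lem:bad} and~\eqref{eq:chess},
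\[
\log\E\,e^{\Theta_1\mathsf D_{\rm I}}\le C\beta\mu n+PM\log\big(1+e^{\Theta_1}2^{-h}\big).
\]
Both $M$ and $h$ tend to infinity with $L$, while $n$ is fixed. So this is at most $\eps\Theta_0M\beta/\tau$ for large $L$.

For type II we apply Lemma~\ref{lem:typical} with $\lambda=\Theta_1/(\eps\nu\eta\sL w^2)$, which is at most $\lambda_0$ for large $L$. Since $N=\nu\sL^3$ and $\sL^2/w^2\le2M$,
\[
\log\E\,e^{\Theta_1\mathsf D_{\rm II}}\le\tfrac12\eps\Theta_1PM=\eps\Theta_0M\beta/\tau .
\]
This proves~\eqref{eq:defects}.

By Jensen's inequality, \eqref{eq:defects} remains true with $\Theta_0$ replaced by any $\Theta\in[0,\Theta_0]$. For large $L$ we have $M\ge(1-\eps)\sL m\sigma^2R$. Inserting these bounds in~\eqref{eq:almost} and using~\eqref{eq:s}, we obtain for all $|\varphi|\le\pi$
\begin{align*}
F_N(\varphi)-F_N(0)&\ge(1-\eps)\frac{\Theta M}{qs}\ge(1-C\eps)\,\frac{\sL m\sigma^2}{2s}\,\varphi^2\\
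&\ge(1-C\eps)\,\frac{\sL\nu}{d^2}\,\varphi^2=(1-C\eps)\rho L\varphi^2 .
\end{align*}
This is the lower bound in~\eqref{eq:main}. \qed

\section{Upper bound}\label{sec:UB}

We have $H_N(\varphi)=H_N(0)+2\varphi\mathcal P/L+\rho L\varphi^2$. The Gibbs state of $H_N(0)$ is invariant under complex conjugation, so $\mathcal P$ has expectation zero in it. Using it as a trial state for $H_N(\varphi)$ gives the upper bound in~\eqref{eq:main}. This completes the proof of Theorem~\ref{thm}. \qed

\begin{proof}[Proof of Corollary~\ref{cor}]
The operator $H_N(0)-2\theta\mathcal P/L=H_N(-\theta)-\rho L\theta^2$ is affine in $\theta$. So its free energy is concave in $\theta$, and $-2\langle\mathcal P\rangle/L$ is a supergradient. By periodicity and Theorem~\ref{thm}, for $\theta=2\pi j+\vartheta$ with $|\vartheta|\le\pi$ this free energy equals
\[
F_N(0)+\rho L\big((2\pi j)^2-4\pi j\theta-g(\vartheta)\big),
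\]
where $g$ is convex and $0\le g(\vartheta)\le\eps\vartheta^2$. Hence $2(L\langle\mathcal P\rangle/N-2\pi j)$ is a subgradient of $g$ at $\vartheta$. It vanishes if $\vartheta=0$. Otherwise, let $u=\min\{|\vartheta|,\pi-|\vartheta|\}$. By convexity, the modulus of the subgradient is at most
\[
\frac{\eps(|\vartheta|+u)^2}{u}\le\frac{4\pi\eps|\vartheta|}{\pi-|\vartheta|}\,.\qedhere
\]
\end{proof}

\end{document}
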